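\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\sub}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\Sl}{\mathcal S}
\newcommand{\Pol}{\mathcal P}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cd}{codeg}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

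\title{Spectral gaps and the cohomology of $\SL_n(\Z)$:\\ the Church--Farb--Putman conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the rational cohomology of $\SL_n(\Z)$ near its virtual cohomological dimension $\binom n2$ and obtain three results.
(1) The cohomology vanishes in degree $\binom n2-i$ for all $i\le n-2$, as conjectured by Church, Farb, and Putman.
(2) An explicit series gives the Betti numbers in the next three degrees for every $n$, and in all degrees for $n\le 11$.
(3) The same series describes, in all ranks and degrees, the summand on which a Hecke operator has the same eigenvalue as on the constants.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma_n=\GL_n(\Z)$. We write $\eps=+$ for the trivial character of $\GL_n(\R)$ and $\eps=-$ for the sign of the determinant. The real cohomology of $\SL_n(\Z)$ is the sum of the two groups $H^*(\Gamma_n;\eps)$. By Borel and Serre \cite{BS}, it vanishes above degree $\binom n2$.

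\sub{The vanishing conjecture.}
Borel \cite{Bo} computed this cohomology in degrees that are small compared with $n$. Church, Farb, and Putman \cite[Conjecture 2]{CFP} predicted that at the other end it vanishes in the top $n-1$ degrees.

Vanishing in degree $\binom n2-i$ was proved for $i=0$ by Lee and Szczarba \cite{LS}, for $i=1$ by Church and Putman \cite{CP}, and for $i=2$ by Br\"uck, Miller, Patzt, Sroka, and Wilson \cite{BMPSW}. These proofs use partial resolutions of the Steinberg module, with one more step for each new $i$. To our knowledge, no case $i\ge3$ has been established for all large $n$. We prove the whole conjecture.

\begin{Thm}\label{A}
$H^{\binom n2-i}(\SL_n(\Z);\Q)=0$ whenever $i\le n-2$.
\end{Thm}

\sub{The first non-zero groups.}
Put $e_k(y)=\prod_{1\le j<k}(1+y^{4j+1})$ and
\[
\Phi_+=\frac{1+xy}{1-\sum_{k\ge1}x^{2k+1}y^{4k+2}e_k(y)},\qquad
\Phi_-=\frac{1+x^2y^3}{1-\sum_{k\ge1}x^{2k+2}y^{6k+4}e_k(y)} .
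\]

\begin{Thm}\label{B}
Suppose that $i\le n+1$ or $n\le 11$. Then the dimension of $H^{\binom n2-i}(\SL_n(\Z);\Q)$ is the coefficient of $x^ny^{n+i}$ in $\Phi_++\Phi_-$.
\end{Thm}

Every monomial $x^ny^j$ in the denominators has $j\ge 2n$. Therefore
\begin{equation}\label{eq:line}
x^ny^j \text{ occurs in } \Phi_\pm \text{ only if } j\ge 2n-1,
\end{equation}
and Theorem \ref{B} contains Theorem \ref{A}. For $n\ge3$ the Betti number with $i=n-1$ is the number of ways to write $n-1$ as an ordered sum of odd integers $\ge3$.

Many classes in these degrees were known. Brown \cite{Br} and Brown, Hu, and Panzer \cite{BHP} constructed classes from invariant forms. Further classes come from the Hopf algebra structures of Ash, Miller, and Patzt \cite{AMP} and of Brown, Chan, Galatius, and Payne \cite{BCGP}. The series $\Phi_+/(1+xy)$ counts a tensor algebra introduced in \cite{BCGP}. Our results concern dimensions only, and we make no claim about products.

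\sub{The spectrum of a lattice.}
Let $D_n$ be the symmetric space of inner products on $\R^n$ up to scale. The orbifold $Y_n=\Gamma_n\backslash D_n$ parametrizes Euclidean lattices up to similarity. A lattice has Harder--Narasimhan slopes $\mu_1\le\dots\le\mu_n$, which we regard as its spectrum. It tends to infinity in $Y_n$ exactly when the largest of the gaps $\gamma_i=\mu_{i+1}-\mu_i$ does.

For a prime $p$, let $T$ be the Hecke operator that averages over the sublattices of index $p$. The subscript $1$ will denote its generalized eigenspace for the eigenvalue $1$.

\begin{Thm}\label{C}
Fix $n$ and a sufficiently large prime $p$. For every $j$, the dimension of $H_c^{j-1}(Y_n;\eps)_1$ is the coefficient of $x^ny^j$ in $\Phi_\eps$.
\end{Thm}

The closest earlier work is Franke's topological model \cite{Fr2} for the summand of the cohomology of congruence subgroups that belongs to the Hecke character of the constants. Our Proposition \ref{prop:model} is in essence a level one case of that model. We prove it without Eisenstein series and then evaluate it.

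\sub{Lattices with large gaps.}
A subset $S\subset\{1,\dots,n-1\}$ cuts $n$ into parts $n_1,\dots,n_r$. For $R\ge0$ let
\[ U_S^R=\{L\in Y_n \mid \gamma_i(L)>R \text{ for all } i\in S\},\qquad Y_S=Y_{n_1}\times\dots\times Y_{n_r}. \]
Cutting a lattice at its gaps gives a map $\gr\colon U_S^R\to Y_S$. Let $\Sl(\cdot)$ denote the complex of $\eps$-twisted forms that grow subexponentially together with all their derivatives. Let $I_S\subset\Sl(Y_S)$ consist of the forms that are $\eps$-equivariant under all of $\prod\GL_{n_j}(\R)$. Theorem \ref{C} rests on the following local statement.

\begin{Thm}\label{D}
\begin{enumerate}
\item The map $\gr^*\colon\Sl(Y_S)\to\Sl(U_S^R)$ is a quasi-isomorphism.
\item If $p$ is sufficiently large, then $1-T$ induces an invertible operator on $\Sl(Y_S)/I_S$.
\end{enumerate}
\end{Thm}

The first part is close to the local calculation behind Zucker's theorem on $L^p$-cohomology \cite{Zu}.

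\sub{Proof of Theorems \ref{A}--\ref{C}.}
We use the method by which Prokhorova \cite{Pr} compares spaces of unbounded Fredholm operators. She covers them by the sets on which the spectrum has prescribed gaps. On each intersection an operator splits at the gaps, and the factor in which the two spaces differ is contractible. A theorem of tom Dieck \cite{tD} then glues the local equivalences.

Here the sets $U_S^R$ form such a covering of the end of $Y_n$, and a \v Cech complex does the gluing. Theorem \ref{D} says that, after localizing at $T=1$, only invariant forms survive on each intersection. The resulting complex is dual to the bar complex of a simple algebra. This proves Theorem \ref{C}.

By Franke \cite{Fr1}, the remaining cohomology comes from Eisenstein series and cusp forms involving some $\GL_d$ with $d\ge2$. We apply the same scheme a second time, with the infinitesimal character as the spectrum. We cut it at suitable places and compare two modules that are filtered in the same pattern, one graded piece at a time (Proposition \ref{prop:split}). Each resulting factor is either a discrete automorphic representation or is controlled by Theorem \ref{C}. Finally, cusp forms of level one have large weight, and this keeps their contribution out of the range of Theorem \ref{B}.

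Grbac and Grobner \cite{GG} earlier combined Franke's filtration with such weight bounds to study $\SL_n(\Z)$ just beyond Borel's range. For Theorem \ref{A} the graded pieces of the filtration do not suffice, because they have a great deal of cohomology in the forbidden degrees. Theorem \ref{C} and Proposition \ref{prop:split} show that it cancels.

\section{Preliminaries: lattices, forms, and Hecke operators}

\sub{Slopes.}
The slope of a lattice $L$ is $\mu(L)=\log\vol(L)/\rk L$. Define $\mu_1\le\dots\le\mu_n$ by requiring that $i\mapsto\mu_1+\dots+\mu_i$ be the lower convex hull of the points $(\rk M,\log\vol M)$, $M\subset L$. Put $\rho=\mu_n-\mu_1$. We use the following facts of reduction theory; see \cite{St,Gr,Bk}.

\begin{itemize}
\item[(L1)] $L\in U_S^R$ if and only if $L$ has a flag of summands whose graded pieces $L_1,\dots,L_r$ have ranks $n_j$ and satisfy $\mu_{\min}(L_{j+1})-\mu_{\max}(L_j)>R$. This flag is unique, and the spectrum of $L$ is the union of the spectra of the $L_j$.
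\item[(L2)] The gaps $\gamma_i$ are Lipschitz functions on $D_n$. Passing to a sublattice of index $p$ moves each $\mu_i$ by at most $\log p$.
\item[(L3)] Up to a bounded error, $\mu_i$ is the logarithm of the $i$-th successive minimum. The dual lattice has the opposite spectrum.
\item[(L4)] The function $\rho$ is proper on $Y_n$, and $e^{\eta\rho}$ is integrable for small $\eta>0$. A unit ball in $\SL_n(\R)$ maps to $\SL_n(\Z)\backslash\SL_n(\R)$ with multiplicity $O(e^{C\rho})$.
\end{itemize}

\sub{Coordinates.}
Let $P=P_S\subset\GL_n(\R)$ be the block upper triangular subgroup and $N$ its unipotent radical. Put $D_S=\prod D_{n_j}$. A matrix $g$ defines the norm $|g^{-1}v|$ on $\R^n$, and this gives
\[ D_n=N\times D_S\times\R^{r-1}. \]
The last coordinates are $t_j=\mu(L_{j+1})-\mu(L_j)$, where the $L_j$ are the graded pieces of the standard flag. The group $P$ acts on them by translations. By (L1),
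\begin{equation}\label{eq:U}
U_S^R=P(\Z)\backslash\{(u,y,t)\mid t_j>R+b_j(y)\text{ for all }j\},
\end{equation}
where $b_j=(\mu_{\max}-\mu)(L_j)+(\mu-\mu_{\min})(L_{j+1})$ is a Lipschitz function on $Y_S$.

\sub{Slow forms.}
A form on an open subset of $Y_n$ or $Y_S$ means a smooth form on its preimage in the symmetric space that transforms by $\eps$ under the arithmetic group. We call it \emph{slow} if it and each of its covariant derivatives are $O(e^{\eta\rho})$ for every $\eta>0$. On $Y_S$ we take $\rho=\sum\rho(L_j)$. Slow forms constitute the complex $\Sl(\cdot)$.

The upper triangular matrices with positive diagonal and determinant $1$ act simply transitively on $D_n$. In a left invariant frame on this group the Christoffel symbols are constant. So slowness can be tested on the coefficients of a form and their left invariant derivatives.

Convolution with an invariant kernel of small support replaces a Lipschitz function on $Y_n$ or $Y_S$ by a uniformly close smooth one whose derivatives of each positive order are bounded. We refer to this as \emph{smoothing}.

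\sub{The Hecke operator.}
Every sublattice of index $p$ in $\Z^n$ can be written as $g^{-1}\Z^n$, with $g$ upper triangular and with positive diagonal. By definition, $T\omega$ is the average of the forms $g^*\omega$, one for each sublattice. By (L2), $T$ acts on forms with compact support and on the complexes
\[ \Sl_S=\varinjlim_{R\to\infty}\Sl(U_S^R). \]
It commutes with the restrictions $\Sl_S\to\Sl_{S'}$ for $S\subset S'$. Since $g\in P$, the same formula computes $T$ in the coordinates \eqref{eq:U} when $R$ is large.

A sublattice of index $p$ changes exactly one graded piece $L_j$, and for a given $j$ all sublattices of index $p$ in $L_j$ occur equally often. Hence
\begin{equation}\label{eq:TS}
T\circ\gr^*=\gr^*\circ\,T_S,\qquad T_S=\sum c_jT_j,\quad c_j>0,\quad\sum c_j=1,
\end{equation}
where $T_j$ is the Hecke operator of the $j$-th factor. The operator in Theorem \ref{D}(2) is $1-T_S$.

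\section{Proof of Theorem \ref{D}}\label{sec:D}

\sub{Contraction of the unipotent directions.}
The fibers of $U_S^R\to Y_S\times\R^{r-1}$ are quotients of $N(\Z)\backslash N$ by finite groups, and $\rho$ is constant on them. Their diameters are bounded. Indeed, $N(\Z)\backslash N$ is an iterated Riemannian submersion whose fibers are the flat tori of the lattices $L_i\otimes L_j^\vee$, $i<j$. By (L3), such a lattice is spanned over $\R$ by elements of length at most $Ce^{\mu_{\max}(L_i)-\mu_{\min}(L_j)}\le C$.

For $s\ge0$ let $\phi_s$ be the self-map of $U_S^R$ that adds $s$ to every $t_j$, and let $\xi$ be the generator of this flow. The map $\phi_s$ is right multiplication by a central element of the Levi subgroup. It multiplies the left invariant vector fields in the block $(i,j)$ by $e^{-(j-i)s}$. In particular, the fiber through $\phi_s(x)$ has diameter $O(e^{-s})$.

Define $\Pi\omega$ by averaging $\omega$ over $N(\Z)\backslash N$ and pulling the result back by $(u,y,t)\mapsto(1,y,t)$. In the left invariant coframe, the second step deletes all terms containing a covector dual to $\operatorname{Lie}N$. So $\Pi$ is a projection of $\Sl(U_S^R)$. It commutes with $d$, $\phi_s^*$, and $\iota_\xi$.

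Let $\Pi\omega=0$. Under $\phi_s^*$, the terms of $\omega$ containing a covector dual to $\operatorname{Lie}N$ acquire a factor of at most $e^{-s}$. The other coefficients have mean zero on each fiber, and so do all their left invariant derivatives. A function of mean zero is bounded by the diameter of the fiber times the supremum of its gradient. Since $\rho\circ\phi_s\le\rho+ns$, the form $\phi_s^*\omega$ and each of its derivatives are
\[ O\bigl(e^{-s}e^{\eta(\rho+ns)}\bigr)\quad\text{for every }\eta>0. \]
Therefore
\begin{equation}\label{eq:h}
\omega\mapsto-\int_0^\infty\iota_\xi\phi_s^*\omega\,ds
\end{equation}
preserves slow forms. By Cartan's formula it contracts the complex $\ker\Pi$.

\sub{Contraction of the gaps.}
The image of $\Pi$ is the complex of slow forms on the region $\{t_j>R+b_j(y)\}$ of $Y_S\times\R^{r-1}$. By smoothing, choose a section $t=\tilde b(y)$ of this region with $\tilde b-b$ bounded and with bounded derivatives of each positive order. The homotopy
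\[ (y,t)\mapsto\bigl(y,(1-\theta)t+\theta\tilde b(y)\bigr),\qquad 0\le\theta\le1, \]
stays in the region and increases $\rho$ by a bounded amount. Its derivatives grow at most linearly in $\rho$. Hence its homotopy operator preserves slow forms. This proves part (1).

\sub{Inversion of $1-T_S$.}
Let $Z=\prod\SL_{n_j}(\Z)\backslash\SL_{n_j}(\R)$. Forms on $Y_S$ are vector valued functions on $Z$, subject to equivariance under $\prod\mathrm{SO}(n_j)$ and under a finite group. Both conditions are preserved by $T_S$ and by the mean value operator $\mathrm{Av}$. The constant functions correspond to $I_S$.

By (L4), a form is slow if and only if all its left invariant derivatives, including the form itself, lie in $L^q(Z)$ for every $q<\infty$. For the ``if'' part, the Sobolev inequality on a unit ball gives the bound $O(e^{C\rho/q})$.

For $m\ge2$, the norm of $T$ on the functions of mean zero in $L^2(\SL_m(\Z)\backslash\SL_m(\R))$ tends to zero as $p\to\infty$ \cite{COU}. Choose $p$ so that this norm is less than $1$ for all $2\le m\le n$. By \eqref{eq:TS}, the operator $T_S-\mathrm{Av}$ then has norm $c<1$ on $L^2(Z)$. Its $k$-th power $T_S^k-\mathrm{Av}$ has norm at most $2$ on $L^\infty$, and so at most $2c^{2k/q}$ on $L^q$ for $2\le q<\infty$.

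Thus $\sum_kT_S^k$ converges on the functions of mean zero in each $L^q$. It commutes with left invariant derivatives, so it preserves slow forms of mean zero. It inverts $1-T_S$ on them, which proves part (2). \qed

\section{Proof of Theorem \ref{C}}

\sub{The covering.}
For a family of complexes $C_S$ with compatible maps $C_S\to C_{S'}$, $S\subset S'$, let $\operatorname{Tot}C=\bigoplus_SC_S[-|S|]$ be the total \v Cech complex. The empty set is included.

\begin{lem}\label{lem:cech}
The inclusion of the compactly supported forms into $\Sl_\emptyset$ induces an isomorphism $H_c^*(Y_n;\eps)\cong H^*(\operatorname{Tot}\Sl)$.
\end{lem}

\begin{proof}
The complements of the sets $\bigcup_iU^R_{\{i\}}$ are compact and exhaust $Y_n$. So the kernel of the \v Cech differential on $\Sl_\emptyset$ consists of the compactly supported forms. It remains to prove exactness in positive \v Cech degrees.

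Let $(\omega_S)$ be a cocycle defined at level $R$. By smoothing, choose functions $\chi_i$ with bounded derivatives, equal to $0$ for $\gamma_i\le R+1$ and to $1$ for $\gamma_i\ge R+2$. Put $\psi_i=\chi_i\prod_{j<i}(1-\chi_j)$. The usual cochain $S\mapsto\sum_{i\notin S}\pm\psi_i\,\omega_{S\cup\{i\}}$ is slow and has coboundary $(\sum\psi_i)\,\omega$. This equals $\omega$ at level $R+2$.
\end{proof}

\sub{The model.}
Embed $D_S$ in $D_n$ as the set $\{u=1,\ t=0\}$. Then $D_{S'}\subset D_S$ for $S\subset S'$, and we get restriction maps $I_S\to I_{S'}$. The forms in $I_S$ are closed, being invariant forms on a symmetric space.

\begin{prop}\label{prop:model}
For large $p$ we have $H_c^*(Y_n;\eps)_1\cong H^*(\operatorname{Tot}I)$.
\end{prop}

\begin{proof}
The maps $\gr^*$ do not commute with restrictions, so we use an intermediate family. Let $\Pol_S\subset\Sl_S$ be spanned by products of a polynomial in $t$ and a form on $D_n$ that is $\eps$-equivariant under $P_S$. This is a subcomplex, and $\Pol_S\subset\Pol_{S'}$ for $S\subset S'$. The operator $T-1$ lowers the polynomial degree, so it is locally nilpotent on $\Pol_S$.

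Both $\Pi$ and the homotopy \eqref{eq:h} preserve $\Pol_S$. The complex $\Pi\Pol_S$ is the tensor product of $I_S$ and the polynomial de Rham complex of $\R^{r-1}$. Hence $\gr^*\colon I_S\to\Pol_S$ is a quasi-isomorphism. So is its left inverse $\Pol_S\to I_S$, given by restriction to $D_S$. These left inverses are compatible with enlarging $S$. Therefore
\[ H^*(\operatorname{Tot}\Pol)\cong H^*(\operatorname{Tot}I). \]

By Theorem \ref{D}(1), the map $\gr^*\colon\Sl(Y_S)/I_S\to\Sl_S/\Pol_S$ is a quasi-isomorphism. By Theorem \ref{D}(2), $1-T$ is then invertible on the cohomology of every $\Sl_S/\Pol_S$, and hence on $H^*(\operatorname{Tot}(\Sl/\Pol))$. By Lemma \ref{lem:cech}, the long exact sequence of $\operatorname{Tot}\Pol\subset\operatorname{Tot}\Sl$ consists of finite-dimensional spaces. Taking generalized eigenspaces for the eigenvalue $1$ gives the result.
\end{proof}

\sub{Cohomology of the model.}
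We have $I_S=I_{n_1}\otimes\dots\otimes I_{n_r}$, where $I_m$ is the space of $\eps$-equivariant forms on $D_m$. These spaces are known from the cohomology of $\mathrm{SU}(m)/\mathrm{SO}(m)$; see \cite{Bo,BHP}.

For $\eps=+$, the space $I_m$ is the exterior algebra on the forms $\omega_k=\operatorname{tr}(X^{-1}dX)^{4k+1}$ with $3\le2k+1\le m$, where $X$ is the Gram matrix. The remaining $\omega_k$ vanish on $D_m$. For $\eps=-$, the space $I_m$ is zero if $m$ is odd. If $m$ is even, it is the same exterior algebra multiplied by the Euler form, which has degree $m$. On block diagonal matrices, the $\omega_k$ are additive and the Euler form is multiplicative.

Restriction therefore makes $A=\R\oplus\bigoplus_{m\ge1}I_m^\vee$ an algebra graded by rank and degree. Let $\Lambda_l$ be the exterior algebra on $z_1,\dots,z_l$, with $z_k$ of rank $0$ and degree $4k+1$. Then
\[
A=\R\oplus\bigoplus_{m\ge1}\sigma^m\Lambda_{\lfloor(m-1)/2\rfloor}\quad(\eps=+),\qquad
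A=\R\oplus\bigoplus_{m\ge1}\sigma^m\Lambda_{m-1}\quad(\eps=-).
\]
Here $\sigma$ is central, with rank and degree $(1,0)$ in the first case and $(2,2)$ in the second.

The complex $\operatorname{Tot}I$ is the rank $n$ part of the dual of the reduced bar complex of $A$, with bar length $r=|S|+1$. Thus $H^{j-1}(\operatorname{Tot}I)$ is the part of $\Ext_A(\R,\R)$ of rank $n$ and total degree $j$.

The element $\sigma$ is not a zero divisor, and it divides every product of two elements of positive rank. So $A/\sigma A=\R\oplus W$ with $W^2=0$, and $\Ext_{A/\sigma A}(\R,\R)$ is the tensor algebra on $W^\vee$ shifted up by one degree. A basis of $W$ is indexed by the non-constant monomials in the $z_i$. A monomial with largest index $k$ is multiplied by $\sigma^{2k+1}$ if $\eps=+$, and by $\sigma^{k+1}$ if $\eps=-$. Hence the series of this tensor algebra is the reciprocal of the denominator of $\Phi_\eps$.

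The change of rings spectral sequence for $A\to A/\sigma A$ has two rows, each free of rank one over $\Ext_{A/\sigma A}(\R,\R)$. The generator of the upper row is dual to $\sigma$. It survives because $\sigma$ is indecomposable in $A$, so the sequence degenerates. This gives the numerator of $\Phi_\eps$ and proves Theorem \ref{C}. \qed

\section{Proof of Theorems \ref{A} and \ref{B}: automorphic forms}

From now on the coefficients are complex. All automorphic representations are over $\Q$ and unramified at every prime. We identify such a representation with its $(\g,K)$-module of level one vectors, where $K$ is the orthogonal group. Automorphic forms may contain polynomials in $h=\log|\det|$, and we write $V[h]=V\otimes\C[h]$. Normalized parabolic induction, an exact functor, is denoted by $\times$.

\sub{Supports.}
A \emph{string} is a finite set of real numbers with consecutive differences $1$. A \emph{support} of rank $n$ is a set $\Sigma$ of cuspidal representations, not necessarily unitary, whose infinitesimal characters partition a string of $n$ numbers. We call these numbers \emph{entries}. The \emph{center} $c(B)$ of a subset $B\subset\Sigma$ is the mean of its entries.

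A member of rank one is a character $|\cdot|^y$. We identify it with $y$ and call it a \emph{free entry}. Members of rank $d\ge2$ are called \emph{big}.

By Clozel's purity lemma \cite[Lemme 4.9]{Cl}, a big member $\pi$ is induced at infinity from $\lfloor d/2\rfloor$ essentially discrete series of $\GL_2(\R)$ and, if $d$ is odd, one character. All these factors have center $c(\pi)$. The two entries of a discrete series factor form an \emph{arc}. The length $w(\pi)$ of the outermost arc is the motivic weight of $\pi$.

Chenevier and Lannes \cite[Theorem F]{CL} list all algebraic cuspidal representations of $\mathrm{PGL}_d$ of level one and motivic weight at most $22$. Their list gives
\begin{equation}\label{eq:CL}
w\ge11\ \ (d=2),\qquad w\ge22\ \ (d=3),\qquad w\ge19\ \ (d=4),\qquad w\ge23\ \ (d\ge5).
\end{equation}

Let $\A_\Sigma$ be the space of level one automorphic forms on $\GL_n$ with cuspidal support $\Sigma$. Franke's theorem \cite[Theorem 18]{Fr1}, the decomposition by cuspidal support \cite[III.3.2]{MW2}, and Wigner's lemma give a Hecke equivariant isomorphism
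\begin{equation}\label{eq:Franke}
H^*(\Gamma_n;\eps)=\bigoplus_{\Sigma}H^*(\g,K;\A_\Sigma\otimes\eps).
\end{equation}
The sum runs over the supports of rank $n$ and center $0$.

\sub{Constant terms.}
Let $\mathbf B=(B_1,\dots,B_r)$ be an ordered partition of $\Sigma$. Taking the constant term and projecting to one cuspidal support of the Levi subgroup gives a homomorphism
\[ \kappa_{\mathbf B}\colon\A_\Sigma\to\A_{B_1}\times\dots\times\A_{B_r}. \]
These maps are transitive under refinement. The maps $\kappa_o$, with $o$ running over the total orders of $\Sigma$, have no common kernel \cite[I.3.7]{MW2}.

\sub{Links and blocks.}
A \emph{link} is a pair $\{\pi,\pi|\det|\}\subset\Sigma$. It is \emph{increasing} in an order $o$ if $\pi$ precedes $\pi|\det|$. A set $J$ of links divides $\Sigma$ into connected components, which we call the \emph{blocks} of $J$.

By M\oe glin and Waldspurger \cite{MW1}, each block is the cuspidal support of exactly one essentially square integrable automorphic representation. Conversely, the support of such a representation is always a chain $\pi,\pi|\det|,\dots,\pi|\det|^{t-1}$. Its only non-zero cuspidal constant term belongs to the increasing order. We use the same letter for a block and its representation. A block of free entries is a character of the determinant. The other blocks are called \emph{big}.

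\sub{Eisenstein series.}
For an ordering $v=(\delta_1,\dots,\delta_r)$ of the blocks of $J$, put
\[ V_v=\delta_1[h]\times\dots\times\delta_r[h]. \]
This space is spanned by the vectors $q(\partial_s)f_s|_{s=0}$. Here $q$ is a polynomial and $f_s$, $s\in\C^r$, is a flat section of $\delta_1|\det|^{s_1}\times\dots\times\delta_r|\det|^{s_r}$.

For each $J$, fix an ordering $v(J)$ with weakly decreasing centers. Let
\[ \Eis_J\colon V_{v(J)}\to\A_\Sigma \]
be the linear map sending $q(\partial_s)f_s|_{s=0}$ to the \emph{main value} of the derivative $q(\partial_s)E(f_s)$ of the Eisenstein series. The main value is the constant Laurent coefficient at $s=0$ along a fixed generic line.

Franke \cite[Theorem 14]{Fr1} constructs a finite filtration of $\A_\Sigma$ whose quotients are spanned by such main values. They are attached to discrete data with parameter in the closed positive chamber, one datum from each conjugacy class. We need only the consequence
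\begin{equation}\label{eq:span}
\A_\Sigma=\sum_J\operatorname{im}\Eis_J .
\end{equation}

For another ordering $v$ of the blocks of $J$, let $M(v,s)$ be the standard intertwining operator from the order $v(J)$ to the order $v$.

\begin{lem}\label{lem:ct}
\begin{enumerate}
\item $\kappa_o\Eis_J=0$ unless every link of $J$ is increasing in $o$.
\item $\kappa_{v(J)}\Eis_J$ is the identity of $V_{v(J)}$.
\item If $M(v,s)$ is holomorphic and invertible at $s=0$, then $\kappa_v\Eis_J$ is a bijection $V_{v(J)}\to V_v$.
\end{enumerate}
\end{lem}

\begin{proof}
A constant term of $E(f_s)$ is a sum over double cosets of the Weyl group. Each summand is obtained by taking a constant term of $f_s$, shuffling the parts of the different blocks by an intertwining operator, and forming an Eisenstein series on the Levi subgroup; see \cite[II.1.7]{MW2} and, for non-cuspidal data, \cite{BL}.

The entries of $\Sigma$ are distinct. So different ordered partitions with the same ranks have different infinitesimal characters on the Levi subgroup. The corresponding components of the constant term therefore stay separate when we pass to Laurent coefficients at $s=0$.

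Only shuffles of the increasing orders of the blocks occur, which gives (1). The component indexed by $v$ comes from a single double coset and equals $M(v,s)f_s$. This gives (2). Under the hypothesis of (3), the map is $q(\partial_s)f_s|_0\mapsto q(\partial_s)M(v,s)f_s|_0$. It is triangular with respect to $\deg q$, with $M(v,0)$ on the diagonal.
\end{proof}

Define submodules of $\A_\Sigma$ by
\[ \A_\Sigma^J=\{\varphi\mid \kappa_o\varphi=0\text{ unless every link of $J$ is increasing in }o\}. \]

\begin{lem}\label{lem:basis}
As a vector space, $\A_\Sigma^J=\bigoplus_{J'\supset J}\operatorname{im}\Eis_{J'}$. The map $\kappa_{v(J)}$ induces an isomorphism of modules $\A_\Sigma^J/\sum_{J'\supsetneq J}\A_\Sigma^{J'}\cong V_{v(J)}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:ct}(1), the summands lie in $\A^J_\Sigma$. Let $\varphi=\sum_{J'}\Eis_{J'}f_{J'}$, where the sum is over all sets of links, and let $J_1$ be minimal with $f_{J_1}\ne0$. Refine $v(J_1)$ to a total order $o$ by making each block increasing. The links increasing in $o$ are exactly those of $J_1$. Lemma \ref{lem:ct} gives $\kappa_o\varphi=\kappa_of_{J_1}\ne0$.

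So the sum \eqref{eq:span} is direct, and $\varphi\in\A_\Sigma^J$ forces $J\subset J_1$. This proves the first assertion. For the second, note that no link outside $J$ is increasing in any refinement of $v(J)$. Hence $\kappa_{v(J)}$ kills $\A_\Sigma^{J'}$ for $J'\supsetneq J$, and Lemma \ref{lem:ct}(2) applies.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}: splitting}

\sub{Commuting blocks.}
We say that blocks $\delta$ and $\beta$ \emph{commute} if the intertwining operators between $\delta|\det|^s\times\beta$ and $\beta\times\delta|\det|^s$, in both directions, are holomorphic at $s=0$ on level one vectors. By the functional equation, they are then mutually inverse. Blocks with equal centers commute, since intertwining operators are holomorphic on the unitary axis \cite[Theorem 7.2]{Ar}.

\begin{lem}\label{lem:comm}
Let $\beta=\{b,b+1,\dots,a\}$ be a block of free entries and $\delta$ a big block whose members have even rank. Suppose that $\beta$ lies inside every arc of $\delta$, and that no member of $\delta$ has center $b-\frac12$ or $a+\frac12$. Then $\delta$ and $\beta$ commute.
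\end{lem}

\begin{proof}
The constant term embeds a block into the product of its consecutive sub-blocks, taken in increasing order. The intertwining operator is the restriction of the product of the operators for the sub-blocks. This holds for the convergent integrals, and hence for all $s$. So we may assume that $\delta$ is a single cuspidal representation $\pi$, with center $x$.

Divide $\beta$ into single entries, except that $x-\frac12$ and $x+\frac12$ are kept together if they belong to $\beta$. By hypothesis, either both belong to $\beta$ or neither does. A sub-block with center $x$ commutes with $\pi$. Every other sub-block is an entry $y$ with $u=|y-x|\ge1$.

For such an entry, consider the operator whose source has the factor with the larger center first. By the Gindikin--Karpelevich formula, on level one vectors it is
\[ \frac{L(z)}{L(z+1)}\,M_\infty(z),\qquad z=u\pm s. \]
Here $L$ is the finite part of the standard $L$-function of $\pi|\det|^{-x}$ or of its dual. This function is entire and has no zeros in $\operatorname{Re}z\ge1$ \cite{JS}.

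The operator $M_\infty$ is a product of operators induced from $\GL_3(\R)$, one for each arc of $\pi$. For $\operatorname{Re}z>0$, each is given by a convergent integral and is non-zero. A representation of $\GL_3(\R)$ induced from an essentially discrete series and a character is irreducible when the entry of the character lies strictly inside the arc \cite{SV}. So $M_\infty(u)$ is invertible. Hence the operator is holomorphic and invertible at $s=0$ on each $K$-type, and its inverse is holomorphic too.
\end{proof}

The two excluded positions are those at which the central value $L(\frac12)$ would appear. Since this value can vanish, we treat the links at these positions separately.

\sub{Marked links.}
Call a link \emph{marked} if it joins big members, or if it joins free entries and its midpoint is the center of a big member. Let $\mathcal M$ be a set of links containing all marked ones. For $J\subset\mathcal M$ put
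\[ G_J=\A_\Sigma^J\Big/\sum_{e\in\mathcal M\setminus J}\A_\Sigma^{J\cup\{e\}} . \]
By Lemma \ref{lem:basis}, $\A_\Sigma$ has a finite filtration whose quotients are the modules $G_J$.

Remove the links of $\mathcal M\setminus J$ and keep all the others. Let $\mathbf B=(B_1,\dots,B_r)$ be the resulting connected components of $\Sigma$, listed with weakly decreasing centers. Each $B_i$ is a big block of $J$ or a string of free entries. Let $J_i$ be the set of links of $J$ inside $B_i$.

\begin{prop}\label{prop:split}
The map $\kappa_{\mathbf B}$ induces an isomorphism $G_J\cong\A_{B_1}^{J_1}\times\dots\times\A_{B_r}^{J_r}$.
\end{prop}

\begin{proof}
A link $e\in\mathcal M\setminus J$ is not increasing in any refinement of $\mathbf B$, so $\kappa_{\mathbf B}$ kills $\A_\Sigma^{J\cup\{e\}}$. By transitivity, $\kappa_{\mathbf B}$ maps $\A_\Sigma^{J'}$ into the product of the modules $\A_{B_i}^{J'_i}$ for every $J'$.

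Thus both sides are filtered by the sets $J'$ with $J'\cap\mathcal M=J$, and the map respects the filtrations. By Lemma \ref{lem:basis}, on the graded piece indexed by $J'$ it is
\[ \kappa_v\Eis_{J'}\colon V_{v(J')}\to V_v . \]
Here $v$ lists the blocks of $J'$ in $B_1$ by decreasing centers, then those in $B_2$, and so on. Factor $M(v,s)$ into adjacent transpositions. By Lemma \ref{lem:ct}(3), it suffices to show that two blocks commute whenever $v$ and $v(J')$ order them differently.

We may assume that the two centers differ. Then the blocks are not both big, since big blocks are among the $B_i$. Nor are they both free, since disjoint strings are ordered in the same way as their substrings. So we have a big block $\delta$ and a block $\beta=\{b,\dots,a\}$ of free entries in some string $Q=B_i$. They satisfy
\begin{equation}\label{eq:between}
c(\beta)<c(\delta)\le c(Q)
\end{equation}
or the reversed inequalities. The two cases are symmetric, and we consider the first. We check the hypotheses of Lemma \ref{lem:comm}.

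By \eqref{eq:between}, $c(\delta)$ lies in the convex hull of $Q$. If the members of $\delta$ had odd rank, their middle entries would form a string with center $c(\delta)$, which would meet $Q$. So the rank is even.

Take an arc of one member of $\delta$ and its translates in the other members. Their upper ends form a string, and so do their lower ends. These two strings are disjoint and symmetric about $c(\delta)$, so they lie on opposite sides of $c(\delta)$. They do not meet $Q$, so $Q$ lies between them. Hence $\beta$ is inside every arc of $\delta$.

Since $c(\beta)<c(Q)$, the entry $a$ is not the top of $Q$. The link $\{a,a+1\}$ thus lies in $Q$ but not in $J'$, so it is unmarked. Therefore no member of $\delta$ has center $a+\frac12$.

Finally, the centers of the members of $\delta$ form a string. If this string contained $b-\frac12$, its top would be at most $a-\frac12$, and its bottom at most $b-\frac12$. Then $c(\delta)<c(\beta)$, contrary to \eqref{eq:between}.
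\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}: degrees}

\sub{Codegree.}
Let $V$ be a $(\mathfrak{gl}_m,\mathrm O(m))$-module. Define $\cd V$ as the least $j$ such that
\[ H^{m(m+1)/2-j}(\g,K;V\otimes F)\ne0 \]
for some irreducible finite-dimensional representation $F$ of $\GL_m(\R)$. If there is no such $j$, put $\cd V=\infty$. For an exact sequence $0\to V'\to V\to V''\to0$ we have
\begin{equation}\label{eq:ses}
\cd V\ge\min(\cd V',\cd V''),\qquad \cd V'\ge\min(\cd V,\cd V''-1).
\end{equation}

\begin{lem}\label{lem:ind}
Let $V_1,\dots,V_r$ be unions of modules of finite length, whose generalized infinitesimal characters are disjoint subsets $E_1,\dots,E_r$ of a string. Then
\[ \cd(V_1\times\dots\times V_r)\ge\sum\cd V_i+\#\{(y,y')\in E_i\times E_j\mid i<j,\ y<y'\}. \]
\end{lem}

\begin{proof}
This is the calculation of \cite[III.3.3]{BW}. Let $\mathfrak n$ be the nilradical of the parabolic subalgebra. Shapiro's lemma and the Hochschild--Serre spectral sequence reduce the cohomology of the induced module to that of the Levi subgroup, with coefficients in $\bigotimes V_i\otimes H^\ell(\mathfrak n;F)$ twisted by the square root of the modulus character.

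By Kostant's theorem and Wigner's lemma, at most one irreducible summand of $H^*(\mathfrak n;F)$ contributes. Its degree $\ell$ is the number of pairs $(y,y')\in E_i\times E_j$ with $i<j$ and $y>y'$. By the K\"unneth formula, the codegree is at least $\sum\cd V_i+\dim\mathfrak n-\ell$.
\end{proof}

We call the pairs counted in Lemma \ref{lem:ind} \emph{inversions}.

\sub{Strings of free entries.}
This is where Theorem \ref{C} enters. Poincar\'e duality on $Y_m$ gives
\begin{equation}\label{eq:PD}
H^{m(m+1)/2-j}(\Gamma_m;\eps)\cong H_c^{j-1}(Y_m;\eps')^\vee,
\end{equation}
where $\eps'$ is the product of $\eps$ and the orientation character. The transpose $T^\vee$ of $T$ is the averaging operator of the inverse double coset.

\begin{lem}\label{lem:free}
Let $Q$ be a string of $m$ free entries and $J$ a set of its links. Then $\cd\A_Q^J\ge2m-1-2|J|$.
\end{lem}

\begin{proof}
After a twist we may assume that $c(Q)=0$. By Wigner's lemma, only the characters $F=\eps$ matter.

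Let $J=\emptyset$. The maps $\kappa_o$ embed $\A_Q$ into a sum of principal series with polynomial coefficients. Their Satake parameters are those of the trivial representation. Hence $T^\vee-1$ is locally nilpotent on $\A_Q$. So the summand of \eqref{eq:Franke} indexed by $Q$ lies in the dual of $H_c^*(Y_m;\eps')_1$. Theorem \ref{C} and \eqref{eq:line} give $\cd\A_Q\ge2m-1$.

Now let $e\notin J$ be a link, cutting $Q$ into an upper string $Q_1$ and a lower string $Q_2$. Proposition \ref{prop:split} with $\Sigma=Q$ and $\mathcal M=J\cup\{e\}$ gives an exact sequence
\[ 0\to\A_Q^{J\cup\{e\}}\to\A_Q^J\to\A_{Q_1}^{J_1}\times\A_{Q_2}^{J_2}\to0. \]
By induction on $|J|$ and Lemma \ref{lem:ind}, the last term has codegree at least $2m-2-2|J|$. By \eqref{eq:ses}, the first has codegree at least $2m-3-2|J|$.
\end{proof}

\sub{Big blocks.}
An \emph{atom} is an arc, or an entry that is not an end of an arc. To a pair of atoms we assign the weight $2$ if they are nested arcs, and the weight $1$ if they are crossing arcs or an arc and a single entry inside it. All other pairs have weight $0$. In either order, two atoms produce at least as many inversions as their weight. For $B\subset\Sigma$, let $\lambda(B)$ be the number of arcs of $B$ plus the total weight of all pairs of atoms of $B$.

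\begin{lem}\label{lem:big}
A big block $\delta$ satisfies $\cd\delta[h]\ge1+\lambda(\delta)$.
\end{lem}

\begin{proof}
Let $\delta$ have $t$ members of rank $d$. At infinity, $\delta$ is induced from $\lfloor d/2\rfloor$ Speh representations of $\GL_{2t}(\R)$ and, if $d$ is odd, a character of $\GL_t(\R)$ \cite{MW1,Vo}.

Each Speh factor is cohomologically induced from $\GL_t(\C)$. Its cohomology therefore stays at distance at least
\[ \tfrac12\bigl(t(2t+1)-t^2\bigr)=t+\tbinom t2 \]
from the bottom and top degrees \cite{Sp,VZ}. This number counts the $t$ arcs of the factor and their pairwise crossings. Lemma \ref{lem:ind} now gives $\cd\delta\ge\lambda(\delta)$.

The center of $\g$ has cohomology in degrees $0$ and $1$ with coefficients in $\C$, but only in degree $0$ with coefficients in $\C[h]$. Hence $\cd\delta[h]=\cd\delta+1$.
\end{proof}

\sub{The count.}
We now combine these estimates with the weight bounds \eqref{eq:CL}.

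\begin{prop}\label{prop:count}
If a support $\Sigma$ of rank $n$ has a big member, then $\cd\A_\Sigma\ge2n+2$.
\end{prop}

\begin{proof}
Let $\mathcal M$ be the set of marked links. By \eqref{eq:ses}, it suffices to bound $\cd G_J$ for $J\subset\mathcal M$. Call a maximal string of free entries a \emph{run}. Let $n_0$ be the number of free entries, $r_0$ the number of runs, $m_0$ the number of marked links between free entries, and $b_0$ the number of big blocks of $J$.

Apply Proposition \ref{prop:split}. The factor belonging to a big block $\delta$ is $\delta[h]$, by Lemma \ref{lem:basis}. A marked link between free entries either cuts a run or belongs to $J$. In the sum of the bounds of Lemma \ref{lem:free}, it costs $1$ in the first case and $2$ in the second. Lemmas \ref{lem:ind}--\ref{lem:big} therefore give
\[ \cd G_J\ge b_0+\lambda(\Sigma)+2n_0-r_0-2m_0. \]
With sums running over the big members $\pi$, of ranks $d(\pi)$, this reads
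\begin{equation}\label{eq:excess}
\cd G_J-(2n-1)\ge\lambda(\Sigma)-2\sum d(\pi)-(r_0-1-b_0)-2m_0 .
\end{equation}
We distribute the right hand side among the big members. To each $\pi$, with rank $d$ and motivic weight $w$, attach three numbers:
\begin{itemize}
\item $f$, the number of free entries inside its outermost arc;
\item $r$, the number of free entries lying directly below an entry of $\pi$ other than its lowest one, so that $r\le\min(f,d-1)$;
\item $m$, equal to $1$ if $c(\pi)$ is the midpoint of a link between free entries and to $0$ otherwise.
\end{itemize}
Clearly $m_0\le\sum m$, and $m=0$ when $d$ is odd.

Every run, with at most one exception, lies directly below an entry of a big member $\pi$. If this is the lowest entry of $\pi$, then $\pi|\det|^{-1}\notin\Sigma$, so $\pi$ is the lowest member of its block. This happens at most $b_0$ times. Hence $r_0-1-b_0\le\sum r$.

The atoms of $\pi$ alone contribute $\lambda(\pi)=\lfloor d^2/4\rfloor$ to $\lambda(\Sigma)$. For atoms of different members, share the weight of a crossing equally between the two arcs, and give every other weight to the enclosing arc. Each arc then receives at least $\frac12$ for every entry of another member inside it, and $1$ if that entry is free.

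The outermost arc of $\pi$ encloses $w+1-d$ entries of other members, so it receives at least $(w+1-d+f)/2$. If $d\ge4$ and $m=1$, a second arc of $\pi$ receives at least $2$, which cancels the term $-2m$. Thus the right hand side of \eqref{eq:excess} is at least $\sum s(\pi)$, where
\[
s(\pi)=\begin{cases}
\lfloor d^2/4\rfloor+\frac12(w+1-d+f)-2d-r&\text{if }d\ge3,\\[2pt]
\frac12(w-1+f)-3-r-2m&\text{if }d=2.
\end{cases}
\]

Let $d\ge3$. Since $f/2-r\ge-(d-1)/2$, we have
\[ s(\pi)\ge w/2+\lfloor d^2/4\rfloor-3d+1 . \]
The number $\lfloor d^2/4\rfloor-3d+1$ equals $-6$ for $d=3$ and $-7$ for $d=4$, and it is always at least $-8$. By \eqref{eq:CL}, $s(\pi)\ge\frac52$.

Let $d=2$. Then $w\ge11$ and $r\le1$. Also $f\ge r+2m$, because the entry directly below the top of the arc is not one of the two entries next to its center. Hence
\[ s(\pi)\ge2+f/2-(r+2m)\ge\max\bigl(\tfrac12,\ f/2-1\bigr). \]

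So $\sum s(\pi)\ge\frac52$ if some member has rank at least $3$. Otherwise there are $k\ge1$ big members, all of rank $2$. Each of them has $f\ge10-2(k-1)$, and therefore
\[ \sum s(\pi)\ge k\max\bigl(\tfrac12,\ 5-k\bigr)\ge\tfrac52 . \]
Since the codegree is an integer or $\infty$, we obtain $\cd G_J\ge2n+2$.
\end{proof}

\sub{End of the proof.}
Put $j=n+i$, so that $\binom n2-i=n(n+1)/2-j$. If $i\le n+1$, then by Proposition \ref{prop:count} no support with a big member contributes to \eqref{eq:Franke} in this degree. If $n\le11$, there is no such support at all, because an arc of length at least $11$ needs a string of at least $12$ entries.

In both cases, only the support consisting of free entries remains. As in the proof of Lemma \ref{lem:free}, $T^\vee$ is unipotent on its cohomology. By \eqref{eq:PD},
\begin{equation}\label{eq:all}
H_c^{j-1}(Y_n;\eps)=H_c^{j-1}(Y_n;\eps)_1\qquad\text{if } j\le2n+1\text{ or }n\le11 .
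\end{equation}
Summing over $\eps$ and applying Theorem \ref{C} proves Theorem \ref{B}. Theorem \ref{A} follows by \eqref{eq:line}. \qed

\section{Abelian varieties and small ranks}

Let $\mathbf A_g$ be the moduli space of principally polarized complex abelian varieties of dimension $g$. Whether $H_c^j(\mathbf A_g;\Q)$ vanishes for $j<2g$ and for $j=2g+1$ is discussed as an open question in \cite[Section 1]{BCGP}. We can answer it in weight zero. Let $a_g$ be the number of ways to write $g$ as an ordered sum of odd integers $\ge3$.

\begin{cor}
The group $W_0H_c^j(\mathbf A_g;\Q)$ vanishes for $j<2g$ and for $j=2g+1$. For $j=2g$ it has dimension $a_g$.
\end{cor}

\begin{proof}
Put $\alpha(g,k)=\dim W_0H_c^{2g+k}(\mathbf A_g;\Q)$. The comparison with Quillen's spectral sequence in \cite[Section 1]{BCGP} gives
\[ \dim H_c^{2n+k-1}(Y_n;+)=\alpha(n,k)+\alpha(n-1,k+1). \]
By \eqref{eq:all} and Theorem \ref{C}, the left side is $0$ for $k\le-2$, is $a_{n-1}$ for $k=-1$, and is $a_n$ for $k=0$. Taking these cases in turn, we get $\alpha(g,k)=0$ for $k<0$, then $\alpha(g,0)=a_g$, and then $\alpha(g,1)=0$.
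\end{proof}

\begin{exm}
Theorem \ref{B} gives the Poincar\'e polynomial $1+2z^5+z^8+z^9+z^{10}$ for $\SL_6(\Z)$, in agreement with the computer calculation of \cite{EGS}. For $\SL_8(\Z)$ it gives
\[ 1+z^5+z^7+z^9+2z^{12}+z^{14}+2z^{15}+2z^{16}+z^{17}+2z^{20}+z^{21}. \]
\end{exm}

\begin{exm}
Euler characteristics provide an independent check. At $y=-1$ our series become $(1-x)/(1-x^3)$ and $(1-x^2)/(1-x^4)$. So the alternating sums of the Betti numbers of $\SL_n(\Z)$ for $n=9,10,11$ are $-1,2,0$.

A remark in \cite[Section 1]{BCGP} reports a discrepancy between the tensor algebra and Euler characteristics starting from rank $9$. We therefore evaluate Horozov's sum over torsion elements \cite{Ho} directly. It runs over the characteristic polynomials in which $X\pm1$ occur at most twice each and the three quadratic cyclotomic polynomials at most once each. For $\Gamma_9$ and $\Gamma_{10}$ it gives, respectively,
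\[ -2\cdot\frac{2^2\cdot6^3\cdot4}{24\cdot2\cdot144}=-1,\qquad \frac{2^4\cdot6^4\cdot4}{24^2\cdot144}=1. \]
The second value holds for both characters $\eps$, and for $n\ge11$ the sum is empty. This agrees with the values above.

At $n=12$ each of our series contributes $1$, while the true Euler characteristic is $0$. This is the first rank in which a big member occurs, namely the cusp form of weight $12$. Its arc encloses ten free entries, and this support contributes $-1$ for each $\eps$. In particular, the bound $n\le11$ in Theorem \ref{B} is sharp.
\end{exm}

\section*{Conventions and notations}

{\small
$\Gamma_n=\GL_n(\Z)$, and $\eps=\pm$ is the trivial character or the sign of the determinant.
\\ $D_n$ is the symmetric space of $\SL_n(\R)$, and $Y_n=\Gamma_n\backslash D_n$.
\\ $\mu_i$ are the slopes of a lattice, $\gamma_i$ their gaps, and $\rho=\mu_n-\mu_1$.
\\ $U_S^R$ is the set of lattices whose gaps at the places in $S$ exceed $R$.
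\\ $\Sl$ denotes slow forms and $I$ denotes $\eps$-equivariant forms.
\\ $T$ is the Hecke operator at $p$, normalized to fix the constants.
\\ $\A_\Sigma$ is the space of level one automorphic forms with cuspidal support $\Sigma$.
\\ $\kappa$ denotes constant terms, $\times$ normalized induction, and $c(\cdot)$ the center.
}

\end{document}
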